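# Subexponential algorithms for Subset TSP and Steiner Tree in minor-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In planar graphs with $k$ terminals, Subset TSP can be solved in time $2^{O(\sqrt k\log k)}n^{O(1)}$, and Steiner Tree with polynomial weights in time $n^{O(\sqrt k)}$. The known algorithms depend on a planar embedding. We prove both bounds for all undirected graphs excluding a fixed minor $K_h$, with arbitrary nonnegative weights. The algorithms are deterministic, do not use the graph minor structure theorem, and have exponents polynomial in $h$.

We first give two conditions under which a subgraph can guide a dynamic program. We then construct such a subgraph from optimal Steiner trees on half as many terminals. The main structural fact is that a minimum Steiner tree crosses another minimum Steiner tree, or a minimum tour, only a linear number of times. Its proof adapts a cutting and counting argument introduced by Bougeret, Bravo and Gonçalves for Vertex Cover in string graphs.

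## 1 Introduction

### 1.1 Context and motivation

**The square root phenomenon for terminal problems.** Let $G$ be an edge-weighted $n$-vertex graph with a set $T$ of $k$ terminals. Subset TSP asks for a lightest closed walk visiting $T$, and Steiner Tree asks for a lightest tree containing $T$. The classical algorithms take time $2^kn^{O(1)}$ [8] and $3^kn^{O(1)}$ [6], respectively.

In planar graphs the exponent drops to about $\sqrt k$. Klein and Marx [9] solve Subset TSP in time $(2^{O(\sqrt k\log k)}+W)n^{O(1)}$ for integer weights at most $W$. Marx, Pilipczuk and Pilipczuk [14] remove the dependence on $W$ and allow directed planar graphs. They also solve undirected planar Steiner Tree in time $n^{O(\sqrt k)}\cdot W$.

**Going beyond planar graphs.** Large weights simulate edge deletions and zero weights simulate contractions, so minor-free graphs are the natural limit for such results. Approximation schemes for Subset TSP have reached this limit [13, 5]. On the exact side, pattern-sparse tree decompositions [15] give square root exponents in minor-free graphs. Their parameter, however, is the number of vertices of the solution, which may far exceed $k$.

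Recent preprints also announce subexponential algorithms in general graphs for Hamiltonicity [10] and weighted Steiner Tree [7]. To our knowledge, none of these works answers the following question.

**Do the planar bounds for Subset TSP and Steiner Tree, parameterized by the number of terminals, hold in every proper minor-closed class?**

**Our results.** We answer positively for undirected graphs. The algorithms rest on two properties of an auxiliary subgraph. The first compares its connectivity with that of $G$, and the second compares it with optimal solutions.

**Definition 1.** Let $R$ be a subgraph of $G$ containing $T$, and let $B\subseteq V(G)$. A *$B$-class* is a nonempty set $T\cap V(D)$, where $D$ is a component of $R-B$. It is *closed* if it is also the set of terminals of a component of $G-B$, and *open* otherwise.

**Definition 2.** The subgraph $R$ is a *$(c,\tau)$-guide* if:

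- **(G1)** for every $B\subseteq V(G)$, at most $c|B|$ of the $B$-classes are open;
- **(G2)** $\mathrm{tw}(R\cup S)\le\tau$ whenever $S$ is a minimum Steiner tree or a minimum tour of a nonempty subset of $T$.

Below, $\ell$ is the bit length of the input, and $O_h(\cdot)$ hides a factor polynomial in $h$.

**Theorem** (see Theorem 7). *Given a $(c,\tau)$-guide, both problems can be solved in time $2^{O(c\tau)}n^{O(\tau)}\ell^{O(1)}$.*

**Theorem** (see Theorem 9). *In a $K_h$-minor-free graph, an $(O_h(1),O_h(\sqrt k))$-guide can be built from $O_h(k)$ minimum Steiner trees, each on at most $k/2$ terminals.*

Together they give the main result.

**Theorem 3.** *In undirected $K_h$-minor-free graphs with nonnegative integer weights and $k$ terminals, there are deterministic algorithms solving*

1. *Subset TSP in time $2^{O_h(\sqrt k\log k)}\ell^{O(1)}$;*
2. *Steiner Tree in time $n^{O_h(\sqrt k)}\ell^{O(1)}$.*

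The same bounds hold for the prize-collecting versions (Corollary 10).

### 1.2 Organisation of the paper

Section 2 explains the techniques and their origins, and Section 3 gives preliminaries. Section 4 solves instances that come with a guide. Section 5 defines our guide and derives Theorem 3. Section 6 proves that this guide satisfies (G1) and (G2). Open problems are in Section 7.

## 2 Algorithmic techniques

### 2.1 Bounding the treewidth

Our general plan comes from Klein and Marx [9]. They compute a locally optimal tour and use exchanges to show that its union with some optimal tour has small treewidth. The computed tour then restricts the terminal sets that a dynamic program must consider.

To replace their planar analysis, we use the approach of Bougeret, Bravo and Gonçalves [2], who bound the treewidth of a string graph in terms of a modulator $X$. They cut the paths outside $X$ into pieces with few neighbours in $X$. Either there are few pieces and the treewidth is small, or many pieces have the same neighbourhood and one can branch. They also use random sampling, in the style of Clarkson and Shor [4], to count the pairs of $X$ seen by a common component.

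For us, $X$ is the set of paths of a minimum Steiner tree. We cut a second solution into pieces that each meet three members of $X$. Sampling shows that only $O_h(|X|)$ pairs occur as the two ends of a piece. If a pair occurs too often, an exchange improves the second solution, so no branching is needed. The two solutions therefore cross $O_h(k)$ times, and their union has treewidth $O_h(\sqrt k)$.

### 2.2 Handling vertices of large degree

Small treewidth alone is not enough. Suppose that the computed tree is a star centred at an apex vertex. Deleting the centre leaves $k$ components, and the star says nothing about how a separator distributes them. There is also no embedding to order them.

We therefore declare the vertices of large degree to be *hubs*, compute new trees avoiding them, and repeat $h$ times. All but $O_h(|B|)$ open $B$-classes then have a different neighbour in $B$ for each round. In a $K_h$-minor-free graph, few disjoint connected sets have $h$ neighbours in $B$. This count plays the role of the bound on components with large neighbourhoods in [2].

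### 2.3 Avoiding local search

Local search may take a number of steps that depends on $W$. Our crossing bound does not require the two solutions to have the same terminals. We can thus use exact Steiner trees on at most $k/2$ terminals, computed recursively.

## 3 Preliminaries

### 3.1 Basics

Graphs are simple and undirected, and the input graph is connected. We write $w$ for weights, $\mathrm{dist}$ for distances and $N(C)$ for the neighbours of a set $C$ outside $C$. For a multiset $M$ of edges, $\mathrm{odd}(M)$ is its set of odd-degree vertices. An *$I$-join* is an edge set $M$ with $\mathrm{odd}(M)=I$.

We use the following standard form of treewidth. If $U$ is connected, $\mathrm{tw}(U)\le\tau$ and $t\in V(U)$, then there is an *elimination tree* on $V(U)$, rooted at $t$, with these properties. The set $W_z$ consisting of $z$ and its descendants is connected in $U$ and satisfies $|N_U(W_z)|\le\tau$. Moreover, the sets $W_{z'}$, for the children $z'$ of $z$, are the components of $U[W_z]-z$. Such a tree comes from a perfect elimination ordering, ending at $t$, of an optimal chordal completion.

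### 3.2 Graph classes

**Theorem 4** ([11, 16] and [1]). *There is a positive integer $\delta=O(h\sqrt{\log h})$ such that every $K_h$-minor-free graph on $p$ vertices has at most $\delta p$ edges. Such a graph also has treewidth at most $h^{3/2}\sqrt p$.*

The next lemma follows from a folklore contraction argument.

**Lemma 5.** *Let $G$ be $K_h$-minor-free, let $X\subseteq V(G)$, and let $\mathcal D$ be a family of disjoint connected vertex sets avoiding $X$. In polynomial time one can find $\mathcal C\subseteq\mathcal D$ such that:*

1. *$|\mathcal C|\le\delta|X|$, and each member of $\mathcal C$ has at least two neighbours in $X$;*
2. *$\sum_{C\in\mathcal C}|N(C)\cap X|\le2\delta^2|X|$;*
3. *two distinct vertices of $X$ adjacent to a common member of $\mathcal D$ are adjacent to a common member of $\mathcal C$;*
4. *$\mathcal C$ contains every member of $\mathcal D$ with at least $h$ neighbours in $X$.*

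*Proof.* Scan $\mathcal D$. If the current set has a pair of neighbours in $X$ that is not yet assigned, assign it one such pair and put it in $\mathcal C$.

The assigned pairs are the edges of a minor of $G$ on $X$, which gives item 1. Contracting each member of $\mathcal C$ gives a minor on at most $(1+\delta)|X|$ vertices, which gives item 2. If a set was rejected, every pair of its neighbours in $X$ is assigned. This proves item 3. It also proves item 4, since a rejected set with $h$ such neighbours would give a $K_h$ minor. ∎

### 3.3 Problems

A *tour* of $T$ is a closed walk visiting $T$. Equivalently, it is a connected multigraph of edges of $G$ that contains $T$ and has only even degrees. Its *support* is the underlying simple graph. Some minimum tour uses every edge at most twice, and with positive weights every minimum tour does.

> **Subset TSP** / **Steiner Tree**
>
> **Instance:** a graph $G$, weights $w:E(G)\to\mathbb N$, and terminals $T\subseteq V(G)$.
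>
> **Task:** find a minimum-weight tour of $T$ / a minimum-weight tree containing $T$.
>
> **Parameter:** $k=|T|$.

### 3.4 Preliminary reductions

Weights are *generic* if they are positive and distinct edge sets have distinct weights. Shortest paths are then unique in every subgraph. Hence two shortest paths of the same graph are disjoint or intersect in a common subpath.

**Lemma 6.** *For both problems we may assume that the weights are generic. For Subset TSP we may further replace $G$ by a minor on $O(k^4)$ vertices.*

*Proof.* Number the edges $e_1,\dots,e_m$ and replace $w(e_i)$ by $2^{m+2}w(e_i)+2^i$. The new weights are generic. The added terms contribute less than $2^{m+2}$ to a solution using each edge at most twice. A new optimum is therefore an old optimum.

The second reduction is from [12]. Keep only the shortest paths between terminals. Each pair of these paths creates at most two vertices of degree at least three. Suppress all nonterminal vertices of degree two. This preserves terminal distances and genericity, and leaves $O(k^4)$ vertices. ∎

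From now on all weights are generic.

## 4 Subexponential algorithm for guided instances

Let $R$ be a $(c,\tau)$-guide, with $c,\tau\ge1$ integers. This section does not use minor-freeness. We describe the algorithm for Subset TSP. For Steiner Tree, omit all parity data and conditions.

### 4.1 Algorithm definition

Number the terminals from $1$ to $k$ and fix $t\in T$. Call $B\subseteq V(G)$ *small* if $|B|\le\tau+1$.

Let $\mathcal Z_0$ consist of the sets that are, for some small $B$, a closed $B$-class or a possibly empty union of open $B$-classes. For $A\in\mathcal Z_0$, a small $B$ and $0\le j\le k$, let $\mathrm{cl}(A,B,j)$ be the union of the closed $B$-classes that are contained in $A$ and whose first terminal has number at most $j$. Let $\mathcal Z$ consist of all sets
$$Z'\cup\mathrm{cl}(A,B,j),$$
where $Z'$ is a union of open $B$-classes. Note that $\mathcal Z_0\subseteq\mathcal Z$.

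A *state* is a tuple $s=(Z,B,\pi,I)$, where $Z\in\mathcal Z$, $B$ is small, $\pi$ is a partition of $B$, and $I\subseteq B$. A multiset $M$ of edges *realizes* $s$ if:

- the vertices of each block of $\pi$ are connected by $M$;
- every vertex of $Z$ is connected by $M$ to a vertex of $B$;
- $\mathrm{odd}(M)=I$.

A state is *initial* if $Z=I=\emptyset$ and all blocks of $\pi$ are singletons. The empty multiset realizes every initial state.

Consider states $s,s_1,s_2$ and put $\hat B=B\cup B_1\cup B_2$. Let $M_0$ be a multiset of at most $2\tau$ edges of $G[\hat B]$. Let $\Gamma$ be the graph on $\hat B$ formed by $M_0$ and by a clique on each block of $\pi_1$ and of $\pi_2$. We say that $(s_1,s_2,M_0)$ *yields* $s$ if:

- **(C1)** every component of $\Gamma$ meets $B$, and every block of $\pi$ lies in one component of $\Gamma$;
- **(C2)** $Z\subseteq Z_1\cup Z_2\cup\hat B$;
- **(C3)** $I=I_1\mathbin\triangle I_2\mathbin\triangle\mathrm{odd}(M_0)$.

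In this case, if $M_1$ and $M_2$ realize $s_1$ and $s_2$, then $M_0+M_1+M_2$ realizes $s$. This remains true when the three multisets overlap, since overlaps only add connections and parities add modulo two.

**Algorithm 1:** $\mathrm{DP}(G,T,R,\tau)$

1. Store the empty multiset at every initial state.
2. Perform $2n$ rounds. In each round, consider all $(s_1,s_2,M_0)$ yielding a state $s$, where $s_1,s_2$ held multisets $M_1,M_2$ at the start of the round. Store $M_0+M_1+M_2$ at $s$ if $s$ holds nothing or holds something heavier.
3. Take the multiset stored at $(T\setminus\{t\},\{t\},\{\{t\}\},\emptyset)$. Return an Euler tour of its component containing $t$, or a spanning tree of that component for Steiner Tree.

### 4.2 Correctness and running time analysis

**Theorem 7.** *Algorithm 1 returns an optimal solution in time $2^{O(c\tau)}n^{O(\tau)}\ell^{O(1)}$.*

*Proof.* By (G1), we can enumerate $\mathcal Z$, and hence all states and combinations, in time $2^{O(c\tau)}n^{O(\tau)}$. The stored multiplicities have $O(n+\log\tau)$ bits. This gives the running time. Every stored multiset realizes its state, so the output is feasible if it exists.

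Let $S$ be an optimal solution and let $U$ be the component of $R\cup S$ containing $S$. By (G2), $U$ has an elimination tree rooted at $t$ with $|N_U(W_z)|\le\tau$ for all $z$. Put $B_z=N_U(W_z)\cup\{z\}$.

**Claim 7.1.** *For every $z$ we have $T\cap W_z\in\mathcal Z_0$. The children $z_1,\dots,z_r$ of $z$ can be ordered so that $V_j=W_{z_1}\cup\dots\cup W_{z_j}$ satisfies $T\cap V_j\in\mathcal Z$ for $0\le j\le r$.*

*Proof.* Let $W$ be a component of $U-B$, with $B$ small. Then $T\cap W$ is a union of $B$-classes. Since $W$ is connected in $G-B$, if one of these classes is closed, it is all of $T\cap W$. Taking $B=N_U(W_z)$ proves the first assertion.

Now take $B=B_z$. The terminal set of each $W_{z_j}$ is a union of open $B_z$-classes or a single closed $B_z$-class. List the children of the first kind first. Then list the others by their first terminal. The latter correspond exactly to the closed $B_z$-classes contained in $A=T\cap W_z$. Thus each $T\cap V_j$ has the form $Z'\cup\mathrm{cl}(A,B_z,j')$. ∎

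For $W\subseteq V(U)\setminus\{t\}$, let $S_W$ be the multiset of edges of $S$ with an end in $W$. For $B\supseteq N_U(W)$ disjoint from $W$, put
$$\sigma(W,B)=(T\cap W,\ B\cap V(S),\ \pi,\ \mathrm{odd}(S_W)),$$
where $\pi$ records connectivity in $S_W$. We have $\mathrm{odd}(S_W)\subseteq B\cap V(S)$, because the vertices of $W$ keep all their edges of $S$.

We show, from the leaves upwards, that each state $\sigma(W,B)$ listed below receives a multiset of weight at most $w(S_W)$. These are valid states by Claim 7.1.

- The state $\sigma(V_0,B_z)$ is initial.
- For $j\ge1$, the states $\sigma(V_{j-1},B_z)$ and $\sigma(W_{z_j},N_U(W_{z_j}))$, with $M_0=\emptyset$, yield $\sigma(V_j,B_z)$. Indeed, $S_{V_j}=S_{V_{j-1}}+S_{W_{z_j}}$, the two summands meet only in $B_z$, and $\hat B=B_z\cap V(S)$.
- For $z\ne t$, let $M_0$ consist of the at most $2\tau$ edges of $S$ between $z$ and $N_U(W_z)$. Then $S_{W_z}=S_{V_r}+M_0$. The state $\sigma(V_r,B_z)$, the initial state with $B=\emptyset$, and $M_0$ yield $\sigma(W_z,N_U(W_z))$. For (C1), observe that if $z\in V(S)$, a path of $S$ from $z$ to $t$ reaches $N_U(W_z)$ using edges of $S_{W_z}$. For (C2), observe that if $z$ is a terminal, then $z\in V(S)$ and so $z\in\hat B$.

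These are at most $2n$ combinations in total, so $2n$ rounds suffice. For $z=t$, the state $\sigma(V_r,\{t\})$ is the one read in step 3, and $S_{V_r}=S$. The output therefore exists and is optimal. ∎

## 5 Subexponential algorithms for minor-free graphs

### 5.1 Algorithm definition

Let $G$ be $K_h$-minor-free, let $k\ge9$, and put $\Delta=4\delta^2h+1$.

**Algorithm 2:** $\mathrm{Guide}(G,T)$

1. Set $H_0=T$.
2. For $i=1,\dots,h$:
   - (a) Apply Lemma 5 to $X=H_{i-1}$ and the components of $G-H_{i-1}$. Call the result $\mathcal C_i$.
   - (b) For each $C\in\mathcal C_i$ and $v\in N(C)$, choose a neighbour of $v$ in $C$, called the *port* of $v$ in $C$.
   - (c) For each $C\in\mathcal C_i$, fix $v_C\in N(C)$. Partition $N(C)\setminus\{v_C\}$ into at most nine nonempty sets of size at most $\lfloor k/2\rfloor-1$. Add $v_C$ to each set, and call the results *groups*.
   - (d) For each group of $C$, compute a minimum Steiner tree $F$ of its ports in $G[C]$. Form $F^+$ by joining each vertex of the group to its port.
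   - (e) Let the *layer* $L_i$ be the union of these trees $F^+$. Obtain $H_i$ from $H_{i-1}$ by adding every vertex of degree greater than $\Delta$ in one of them.
3. Return $R=G[H_h]\cup L_1\cup\dots\cup L_h$.

**Lemma 8.** *Algorithm 2 is well defined, and $|H_i|\le3k$ for all $i$. In each round the groups have total size at most $12\delta^2k$.*

*Proof.* We prove $|H_i|\le(1+1/h)^ik$ by induction. If this holds for $i-1$, then $|N(C)|\le3k$. Since $9(\lfloor k/2\rfloor-1)\ge3k$ for $k\ge9$, step (c) is possible.

The groups of $C$ have total size at most $2|N(C)|$. By Lemma 5, all groups of round $i$ have total size at most $4\delta^2|H_{i-1}|$. The leaves of a tree $F^+$ are exactly the vertices of its group. A tree with $p$ leaves has at most $p/(\Delta-1)$ vertices of degree greater than $\Delta$. So at most $|H_{i-1}|/h$ vertices are added. ∎

**Theorem 9.** *Algorithm 2 returns an $(O_h(1),O_h(\sqrt k))$-guide. Apart from computing $O_h(k)$ minimum Steiner trees on at most $k/2$ terminals in induced subgraphs of $G$, it runs in polynomial time.*

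The second sentence follows from Lemma 8. The first is proved in Section 6.

### 5.2 Running time analysis

*Proof of Theorem 3.* Apply Lemma 6. If $k<9$, use [8] or [6].

For Steiner Tree, run Algorithm 2, solving the instances of step (d) recursively, and then run Algorithm 1. Induced subgraphs remain $K_h$-minor-free and keep generic weights, so correctness follows by induction on $k$.

The recursion has depth at most $\log_2k$, and each call makes $O_h(k)$ further calls. The total number of calls is therefore $2^{O_h(\log^2k)}=2^{O_h(\sqrt k)}$. By Theorems 7 and 9, each call spends time $n^{O_h(\sqrt k)}\ell^{O(1)}$ outside its recursive calls. This proves item 2.

For Subset TSP, Lemma 6 gives $n=O(k^4)$. Build the guide using item 2 and run Algorithm 1 for tours. The time is $k^{O_h(\sqrt k)}\ell^{O(1)}$, which proves item 1. ∎

In the prize-collecting versions, the solution must contain a given root $t\in T$. It may miss other terminals by paying their nonnegative integer penalties.

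**Corollary 10.** *Theorem 3 also holds for the prize-collecting versions of both problems.*

*Proof.* For $k<9$, try all subsets of terminals. Otherwise, multiply the penalties by $2^{m+2}$ in Lemma 6 and build the same guide. An optimal solution $S$ is a minimum tree or tour of $T\cap V(S)$, so (G2) applies. By (G1) with $B=\emptyset$, the graph $U$ still contains all terminals.

In a realization, allow vertices of $Z$ not to be connected to $B$, at the cost of their penalties. In a combination, drop (C2) and add the penalties of $Z\setminus(Z_1\cup Z_2\cup\hat B)$. Each stored value is then at least the cost of the stored multiset. In the derivation used for Theorem 7, a missed terminal $z$ is charged exactly once, when $\sigma(W_z,N_U(W_z))$ is formed. ∎

## 6 Proving that Algorithm 2 builds a guide

All graphs in this section are $K_h$-minor-free and have generic weights.

### 6.1 Bounded number of open classes

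**Lemma 11.** *For every $B\subseteq V(G)$, at most $(9h\Delta+\delta)|B|$ of the $B$-classes are open.*

*Proof.* Let $D$ be a component of $R-B$ whose class is open. There is a path $P$ in $G-B$ from a terminal in $D$ to a terminal outside $D$.

Fix $i\in\{1,\dots,h\}$. Both ends of $P$ belong to $H_{i-1}$. Hence $P$ has a subpath from some $u\in H_{i-1}\cap V(D)$ to some $v\in H_{i-1}\setminus V(D)$, with no internal vertex in $H_{i-1}$. This subpath is not a single edge, because $R$ contains $G[H_{i-1}]$ and $v\notin B$. Thus $u$ and $v$ are adjacent to a common component of $G-H_{i-1}$.

By Lemma 5(3), we have $u,v\in N(C)$ for some $C\in\mathcal C_i$. All trees computed in $C$ contain the port of $v_C$. So $L_i$ contains a path from $u$ to $v$ with interior in $C$. This path must meet $B$. Its first vertex $b_i$ in $B$ lies outside $H_{i-1}$ and is joined to $D$ by an edge of $L_i$.

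Suppose that $b_i\notin H_i$ for some $i$. A vertex outside $H_i$ lies in at most nine trees of $L_i$, and has degree at most $\Delta$ in each. At most $9h\Delta|B|$ components $D$ are therefore of this kind.

For every other $D$, we have $b_i\in H_i\setminus H_{i-1}$ for all $i$. Then $D$ has $h$ distinct neighbours in $B$. By items 1 and 4 of Lemma 5, with $X=B$, there are at most $\delta|B|$ such components. ∎

### 6.2 Linear number of crossings

A set $Y$ *cuts* a graph $S$ if it meets every component of $S$ and contains every vertex whose degree in $S$ is not two. The components of $S-Y$ are then paths, which we call *strands*. If $S$ is a forest, it has at most $|Y|$ strands.

**Definition 12.** A family of vertex-disjoint directed paths is *tight* in a graph $G'$ if the following holds. Each member is a shortest path of $G'$. Moreover, any two vertex-disjoint subpaths of members, $Q$ from $x$ to $y$ and $Q'$ from $x'$ to $y'$, each with at least one edge, satisfy at least one of
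$$w(Q)+w(Q')\le\mathrm{dist}_{G'}(x,x')+\mathrm{dist}_{G'}(y,y'),\tag{1}$$
$$\max\{w(Q),w(Q')\}\le\mathrm{dist}_{G'}(y,y').\tag{2}$$

A subfamily of a tight family is tight in every subgraph of $G'$ that contains it.

**Lemma 13.** *Let $S$ be a minimum Steiner tree, the support of a minimum tour, or a minimum $I$-join in $G'$. Let $Y$ contain the terminals (or $I$) and all vertices of degree at least three in $S$. Then $Y$ cuts $S$, there are at most $\delta|Y|$ strands, and they can be directed to form a tight family in $G'$.*

*Proof.* **Trees.** All leaves are terminals, so $Y$ cuts $S$. Root $S$ at a terminal and direct the strands away from the root. Replacing a strand by any path with the same ends keeps the terminals connected, so strands are shortest paths.

Suppose that $x'$ is a descendant of $y$. Delete the edges and internal vertices of $Q$ and $Q'$. Three subtrees remain: one contains $x$, one contains $y$ and $x'$, and one contains $y'$. Shortest paths from $x$ to $x'$ and from $y$ to $y'$ reconnect them, which gives (1). The case where $x$ is a descendant of $y'$ is symmetric.

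Otherwise, neither of $y,y'$ is a descendant of the other. Either one of $Q,Q'$ can then be replaced by a shortest path between $y$ and $y'$. This gives (2).

**Tours.** A subwalk with no internal terminal is a shortest walk between its ends. In particular, the tour never turns back at a nonterminal. It follows that $Y$ cuts $S$, and that each strand, together with the two edges leaving it, occurs as a subwalk. This subwalk is the unique shortest path between two distinct vertices of $Y$. The strands thus give distinct edges of a minor on $Y$, so there are at most $\delta|Y|$ of them.

Direct each strand along one of its traversals. Write the tour as $Q,W_1,Q',W_2$. Follow instead a shortest path from $x$ to $x'$, then $W_1$ backwards, then a shortest path from $y$ to $y'$, and finally $W_2$. This is again a tour, which gives (1).

**Joins.** A minimum $I$-join is a forest with all leaves in $I$, so $Y$ cuts it. Direct its strands arbitrarily. Replacing a strand, modulo two, by a path with the same ends gives another $I$-join, so strands are shortest paths. Replacing $Q$ and $Q'$, modulo two, by shortest paths from $x$ to $x'$ and from $y$ to $y'$ also gives an $I$-join. This proves (1). ∎

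The next lemma is the sampling argument of [2], with the density of minors in place of planarity.

**Lemma 14.** *Let $\mathcal X$ be a family of disjoint connected vertex sets. Let $\mathcal Q$ be a family of vertex-disjoint paths, each meeting at most three members of $\mathcal X$ and having its ends in two distinct members. At most $4\delta|\mathcal X|$ unordered pairs of members occur as the ends of a path of $\mathcal Q$.*

*Proof.* Keep one path for each pair that occurs. Sample each member of $\mathcal X$ independently with probability $1/2$. Select a kept path if its two end members are sampled and its third member, if any, is not. Each kept path is selected with probability at least $1/8$.

Contract the sampled members. The selected paths give distinct edges of a minor on these members. By Theorem 4, the expected number of selected paths is at most $\delta|\mathcal X|/2$. ∎

**Lemma 15.** *Let $F$ be a minimum Steiner tree in $G'$, and let $Y$ contain its terminals and its vertices of degree at least three. Let $\mathcal X$ be its set of strands, and let $\mathcal P$ be a tight family in $G'$. At most $96\delta|\mathcal X|+2|\mathcal P|$ pairs $(A,P)\in\mathcal X\times\mathcal P$ intersect, and each such pair intersects in a common subpath.*

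*Proof.* The last assertion holds because all these paths are shortest paths of $G'$.

Each strand $A$ has two neighbours in $F$, its *anchors*. Let $x\in A$, and let $u$ lie on another strand. The path $F[x,u]$ leaves $A$ through an anchor $a$. Deleting the edges and internal vertices of $F[x,a]$ loses no terminal, and leaves two subtrees containing $x$ and $u$, respectively. By minimality of $F$,
$$\mathrm{dist}_{G'}(x,u)\ge w(F[x,a])>0.\tag{3}$$

We now cut the paths of $\mathcal P$. Suppose that $P$ meets the strands $A_1,\dots,A_r$ in this order. For $1\le j\le\lfloor r/3\rfloor$, choose a subpath of $P$ from $A_{3j-2}$ to $A_{3j}$, and call it a *piece*. The pieces are vertex-disjoint, and each meets exactly three strands.

Let $Q$ be a piece from $x\in A$ to $y\in A'$. Apply (3) to both ends of $Q$, with $u$ a vertex of $Q$ on its middle strand. We obtain anchors $a$ of $A$ and $a'$ of $A'$ such that
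$$w(Q)\ge w(F[x,a])+w(F[y,a']).$$
Give $Q$ the label $(A,A',a,a')$.

**Claim 15.1.** *No two pieces have the same label.*

*Proof.* Suppose that $Q$, from $x$ to $y$, and $Q'$, from $x'$ to $y'$, both have label $(A,A',a,a')$. Let $p,p'$ be the distances in $F$ from $x,x'$ to $a$. Let $q,q'$ be the distances in $F$ from $y,y'$ to $a'$. All four numbers are positive, and
$$w(Q)\ge p+q,\qquad w(Q')\ge p'+q'.$$
Travelling along $A$ and along $A'$ shows that
$$\mathrm{dist}_{G'}(x,x')\le|p-p'|,\qquad \mathrm{dist}_{G'}(y,y')\le|q-q'|.$$
Hence $w(Q)+w(Q')>|p-p'|+|q-q'|$, so (1) fails. Also $\max\{w(Q),w(Q')\}>\max\{q,q'\}>|q-q'|$, so (2) fails. This contradicts tightness. ∎

An unordered pair of strands supports at most eight labels. By Lemma 14, there are at most $32\delta|\mathcal X|$ pieces. Since $r\le3\lfloor r/3\rfloor+2$, summing over $\mathcal P$ gives the bound. ∎

### 6.3 Bounding the treewidth of the union

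**Observation 16.** *Let $U$ be the union of several graphs cut by $Y$ and of some edges with both ends in $Y$. Suppose that at most $p$ pairs of strands from different graphs intersect, each pair in a common subpath. Then at most $2p$ vertices outside $Y$ have degree at least three in $U$.*

Indeed, such a vertex has different pairs of incident edges in two of the graphs. It is therefore an end of the intersection of the two corresponding strands.

For tours we need one more lemma. It splits a tour into a tree and a join, as in the algorithm of Christofides [3].

**Lemma 17.** *The support of a minimum tour of at most $k$ terminals has $O(\delta k)$ vertices of degree at least three.*

*Proof.* Let $S$ be the tour and $G'$ its support. Let $F$ be a minimum Steiner tree of the same terminals in $G'$. Put $I=\mathrm{odd}(F)$, and let $M$ be the multiset difference $S-F$. Then $\mathrm{odd}(M)=I$.

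For any multiset $M'$ with $\mathrm{odd}(M')=I$, the component of $F+M'$ containing $F$ is a tour. So $M$ has minimum weight among these multisets. In particular, $M$ has no repeated edge and is a minimum $I$-join in $G'$.

Let $Y$ consist of the terminals and the vertices of degree at least three in $F$ or in $M$. Then $I\subseteq Y$, $|I|\le2k$ and $|Y|\le4k$. Both $F$ and $M$ are forests cut by $Y$, so each has at most $4k$ strands. By Lemmas 13 and 15, applied in $G'$, only $O(\delta k)$ pairs of their strands intersect. Since $G'=F\cup M$, Observation 16 concludes the proof. ∎

**Lemma 18.** *Let $S$ be a minimum Steiner tree, or the support of a minimum tour, of a nonempty subset of $T$ in $G$. Then $\mathrm{tw}(R\cup S)=O_h(\sqrt k)$.*

*Proof.* Let $Y$ consist of $H_h$, all ports, and all vertices of degree at least three in $S$ or in a tree $F$ computed by Algorithm 2. Lemmas 8 and 17 give $|Y|=O_h(k)$.

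For $1\le i\le h$ and $1\le j\le9$, let $F_{i,j}$ be the union, over $C\in\mathcal C_i$, of the $j$th tree computed in $C$, when it exists. This is a forest. The graph $U=R\cup S$ is the union of $S$, these $9h$ forests, and some edges and vertices inside $Y$. The set $Y$ cuts $S$ and each forest, and each of them has at most $\delta|Y|$ strands.

Fix $F_{i,j}$, and let $S'$ be either $S$ or another forest $F_{i',j'}$ with $i'\le i$. Consider a tree $F$ of $F_{i,j}$, computed in a component $C$. Let $\mathcal P_C$ be the set of strands of $S'$ meeting $C$. These strands avoid $H_{i-1}\subseteq Y$, so they lie in $G[C]$.

We check that $\mathcal P_C$ is tight in $G[C]$. If $S'=S$, this follows from Lemma 13 in $G$. Otherwise, $C$ lies in a single component $C'$ of $G-H_{i'-1}$, since $H_{i'-1}\subseteq H_{i-1}$. All members of $\mathcal P_C$ then belong to one minimum Steiner tree computed in $G[C']$. Lemma 13 makes them tight in $G[C']$, and hence in $G[C]$.

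Apply Lemma 15 to $F$ and $\mathcal P_C$ in $G[C]$, and sum over $C$. The families $\mathcal P_C$ are disjoint, so $F_{i,j}$ and $S'$ have $O(\delta|Y|)$ intersecting pairs of strands. There are $O(h^2)$ choices of $F_{i,j}$ and $S'$. By Observation 16, only $O_h(k)$ vertices of $U$ have degree different from two.

Suppressing the vertices of degree two outside $Y$, and discarding loops and parallel edges, gives a minor of $G$ on $O_h(k)$ vertices. Its treewidth is $O_h(\sqrt k)$ by Theorem 4. Undoing these operations cannot raise the treewidth above the maximum of this value and two. ∎

Lemmas 11 and 18 establish (G1) and (G2). This completes the proofs of Theorems 9 and 3.

## 7 Conclusion and open problems

**Open cases.** The planar algorithm of [14] also solves directed Subset TSP, whereas ours does not. Both inequality (3) and the exchanges of Lemma 13 use paths in either direction. Does directed Subset TSP admit an algorithm with exponent $O(\sqrt k\log k)$ when the underlying graph excludes a fixed minor?

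**The logarithmic factor.** Our dynamic program specifies $O_h(\sqrt k)$ vertices among $k^{O(1)}$ candidates. Can Subset TSP be solved in time $2^{O(\sqrt k)}\ell^{O(1)}$? We do not know this even for planar graphs.

**Lower bounds.** In view of the subexponential algorithms announced in [7, 10], we make no optimality claim based on the Exponential Time Hypothesis. It would be interesting to relate any improvement of Theorem 3 to an improvement in general graphs.

**AI disclosure.** This paper, including its proofs, was produced by an AI model.
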